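\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theo}{Theorem}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lema}[theo]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\title[Hyperbolic Hilbert geometries]{Lipschitz Characterisation of Gromov Hyperbolic Hilbert Geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, up to bi-Lipschitz homeomorphism, the Gromov hyperbolic Hilbert geometries are exactly the Hadamard manifolds of pinched negative curvature. In particular every rank one symmetric space of non-compact type is bi-Lipschitz to a Hilbert geometry.
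\end{abstract}

\maketitle

\section*{Introduction and statement of results}

Every bounded convex open subset of $\R^n$ carries a complete Finsler metric, due to Hilbert, which is projectively invariant and for which segments are geodesics. The ball gives the real hyperbolic space and the simplex gives a normed space. A basic problem is to decide which spaces come from the other convex sets, when distances are compared up to a bounded factor.

On the flat side the answer is known. C.~Vernicos \cite{ver} and A.~Bernig \cite{bernig} proved that polytopes are bi-Lipschitz to the Euclidean space, and by B.~Colbois \& P.~Verovic \cite{cv2} no other convex set is.

On the negatively curved side, much is known about the convex sets themselves. A $C^2$ boundary with positive Gaussian curvature gives a geometry bi-Lipschitz to the real hyperbolic space $\mathbb{H}^n$ (Colbois \& Verovic \cite{cv1}). After work of A.~Karlsson \& G.~Noskov \cite{kn}, Y.~Benoist \cite{be1} characterised Gromov hyperbolicity by the quasisymmetric convexity of the boundary. Less is known about the metric spaces that occur. Benoist \cite{be2} showed that a Gromov hyperbolic Hilbert geometry is quasi-isometric to $\mathbb{H}^n$ when $n=2$, and gave counterexamples for every $n\geq3$. M.~Kapovich \cite{kap} obtained further ones from Gromov--Thurston manifolds. Some symmetric spaces have a convex projective model (see M.~Islam \& G.~Rago \cite{ir} for a recent use in coarse geometry), but in rank one only $\mathbb{H}^n$ does. To our knowledge it was not known whether the complex hyperbolic plane is even quasi-isometric to a Hilbert geometry.

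Here we determine all the spaces that occur. By a \emph{pinched Hadamard manifold} we mean a complete simply connected Riemannian manifold whose sectional curvature lies between two negative constants.

\begin{theo}\label{main}
Let $n\geq2$.
\begin{enumerate}
\item For every pinched Hadamard manifold $M$ of dimension $n$ there are a bounded convex open set $\cC\subset\R^n$, a homeomorphism $\Theta\colon M\to\cC$ and a constant $A$ such that, for all $x,y\in M$,
$$
\frac1A\, d_M(x,y)\leq d_\cC\bigl(\Theta(x),\Theta(y)\bigr)\leq A\, d_M(x,y).
$$
\item Conversely, every Gromov hyperbolic Hilbert geometry of dimension $n$ is bi-Lipschitz homeomorphic to a pinched Hadamard manifold.
\end{enumerate}
\end{theo}

The substance is in the first statement. We obtain $\partial\cC$ from a limit of convex functions whose Hessians imitate larger and larger horospheres of $M$. From one horosphere to the next, lengths are multiplied by factors between $a$ and $b$, where $b$ may be any power of $a$. An error which is a power of $b/a$ could therefore not be absorbed. To avoid such errors we flatten the function into a polyhedral one at each stage and curve every cell anew. The walls between the cells then cost only a power of $\log b$, which the expansion by $a$ does absorb.

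Combined with Benoist's theorem, Theorem \ref{main} gives the following list.

\begin{cor}
For a bounded convex open set $\cC\subset\R^n$, $n\geq2$, the following are equivalent:
\begin{enumerate}
\item $\cC$ is quasisymmetrically convex in the sense of \cite{be1};
\item $(\cC,d_\cC)$ is Gromov hyperbolic;
\item $(\cC,d_\cC)$ is quasi-isometric to a pinched Hadamard manifold;
\item $(\cC,d_\cC)$ is bi-Lipschitz homeomorphic to a pinched Hadamard manifold.
\end{enumerate}
\end{cor}

\begin{cor}
Each of the following spaces is bi-Lipschitz homeomorphic to a Hilbert geometry of the same dimension:
\begin{enumerate}
\item the complex and quaternionic hyperbolic spaces and the Cayley hyperbolic plane;
\item every homogeneous Riemannian manifold of negative curvature;
\item the universal cover of every closed manifold of negative curvature.
\end{enumerate}
\end{cor}

Theorem \ref{main}(1) cannot be made equivariant. A closed orientable quotient of a $4$-dimensional convex domain by a group of projective maps has a stably flat tangent bundle, hence signature zero, whereas a closed complex hyperbolic surface has non-zero signature.

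\subsection*{Note}
Several ingredients come from earlier work. The comparison of a convex set with a model cell by cell follows \cite{ver}. The map which opens up the walls in Step 4 below is a truncated form of the one Bernig uses for polytopes \cite{bernig}. General position is obtained as in Thurston's jiggling lemma \cite{thu} and in \cite{bdg}. Prescribing a metric on a cell by its edge lengths is Regge's device, and the iteration over scales is in the spirit of the Nash--Kuiper theorem.

\section{Definition of Hilbert geometries}

A \emph{convex domain} is a non-empty open convex set $\cC\subset\R^n$ containing no line. It is projectively equivalent to a bounded one. For $p\in\cC$ and $V\neq0$, let $s_\pm\in(0,\infty]$ be the supremum of the $s$ with $p\pm sV\in\cC$, and put
$$
F_\cC(p,V)=\frac12\Bigl(\frac1{s_+}+\frac1{s_-}\Bigr).
$$
The Hilbert distance $d_\cC$ is the length distance of $F_\cC$. Its balls are convex, and its closed balls are compact. Up to a factor $2$, $F_\cC(p,\cdot)$ is the gauge of the Macbeath region
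$$
\cM_p=\{V : p+V\in\cC \text{ and } p-V\in\cC\}.
$$

We will use Benz\'ecri's theorem \cite{benz}: the projective group acts cocompactly on the space of pointed convex domains. When convex domains converge, so do their Hilbert distances, uniformly on compact sets.

Throughout, $m=n-1$. Let $u$ be a convex function on an open convex subset of $\R^m$, extended by $+\infty$, whose epigraph $\cC=\{(x,y):y>u(x)\}$ contains no line. Put
$$
\Delta_\xi u(x)=u(x+\xi)+u(x-\xi)-2u(x),
$$
and for $d>0$ let $\|\cdot\|_{x,d}$ be the norm with unit ball $\{\xi:\Delta_\xi u(x)\leq d\}$. By convexity,
\begin{equation}\label{depth}
\|\cdot\|_{x,d}\leq\|\cdot\|_{x,\theta d}\leq\theta^{-1}\|\cdot\|_{x,d}\qquad(0<\theta\leq1).
\end{equation}

\begin{lema}\label{epigraph}
In the coordinates $(x,t)$ defined by $y=u(x)+e^{-t}$, the metric $F_\cC$ is comparable, with universal constants, to $|dt|+\|dx\|_{x,e^{-t}}$.
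\end{lema}

\begin{proof}
The change of coordinates is locally bi-Lipschitz, so it suffices to compare the two metrics where $u$ is differentiable. Let $d=e^{-t}$ and $p=(x,u(x)+d)$. Write a tangent vector as $V=(\xi,du(\xi)+\theta)$, so that $|dt(V)|=|\theta|/d$. Then $V\in\cM_p$ if and only if, for both signs,
$$
u(x\pm\xi)-u(x)\mp du(\xi)<d\pm\theta .
$$
The two left-hand sides are non-negative and their sum is $\Delta_\xi u(x)$. So the condition implies $|\theta|<d$ and $\Delta_\xi u(x)<2d$, and it follows from $|\theta|<d/2$ and $\Delta_\xi u(x)<d/2$. We conclude by \eqref{depth}.
\end{proof}

\section{Pinched Hadamard manifolds are bi-Lipschitz to Hilbert geometries}

The proof of Theorem \ref{main}(1) has four parts.
\begin{enumerate}
\item We slice $M$ by horospheres and rescale them so that they are almost flat.
\item From a convex function whose Hessian imitates one horosphere, we build a nearby one which imitates the next, with the same constants.
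\item The limit of these functions has an epigraph whose Hilbert geometry imitates a large ball of $M$.
\item We let the radius of the ball tend to infinity.
\end{enumerate}
Most of the work lies in the second part.

\subsection{Horospheres}\label{horo}

Run the Ricci flow on $M$ for a short time. The new metric is bi-Lipschitz to the old one and all the covariant derivatives of its curvature are bounded (W.-X.~Shi \cite{shi}). The bounds on the sectional curvature change by an arbitrarily small amount (V.~Kapovitch \cite{kv}). After scaling, we may thus assume that these derivatives are bounded and that the curvature lies in $[-\kappa^2,-1]$.

Let $\beta$ be a Busemann function. It is smooth, and its derivatives of each positive order are bounded. Indeed, let $f$ be the distance to a point and $\nu=\nabla f$. Differentiating $|\nabla f|^2=1$ shows that, for $k\geq3$, the tensor $\nabla_\nu\nabla^kf+S_k\nabla^kf$ involves only the curvature, its derivatives, and the $\nabla^if$ with $i<k$. Here $S_k$ is the sum of the actions of $\nabla^2f$ on the $k$ arguments. The component $\nabla^kf(\nu,\dots,\nu)$ is also given by lower order terms, and $S_k\geq1$ on the remaining components. Induction and Gronwall's lemma bound $\nabla^kf$ on $\{f\geq1\}$, and the bounds pass to the limit $\beta$.

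The gradient flow of $\beta$ identifies $M$ with $(N\times\R,\ g_t+dt^2)$, where $\dim N=m$. By comparison of Jacobi fields,
\begin{equation}\label{expansion}
e^{2T}g_t\leq g_{t+T}\leq e^{2\kappa T}g_t\qquad(T\geq0).
\end{equation}

\begin{defi}
A pair $(g,g')$ of complete metrics on $N$ is \emph{$\omega$-flat} if every point of $N$ is the centre of a chart onto the ball of radius $1/\omega$ in which $g$ is $\omega$-close to the Euclidean metric, and $g'$ is $\omega$-close to a constant metric, both in the $C^5$ norm.
\end{defi}

Fix $T$. By the bounds on $\beta$, the horospheres have charts of uniform size in which $g_t$ and $g_{t+T}$ have uniformly bounded derivatives. Hence, given $\omega>0$, for $L$ large enough all the pairs $(L^2g_t,L^2g_{t+T})$, $t\in\R$, are $\omega$-flat.

\subsection{From one horosphere to the next}

For a function $u$ with positive definite Hessian we write $|\xi|_u=D^2u(\xi,\xi)^{1/2}$.

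\begin{defi}
Let $U\subset\R^m$ be a closed ball. A \emph{$K$-model} of $(N,g)$ on $U$ is a pair of smooth maps $u\colon U\to\R$ and $\varphi\colon U\to N$ such that $D^2u>0$ and, at every point and for every $\xi$,
\begin{gather*}
K^{-1}|\xi|_u\leq|d\varphi(\xi)|_g\leq K|\xi|_u,\\
|D^3u(\xi,\xi,\xi)|\leq K|\xi|_u^3,\qquad|\nabla d\varphi(\xi,\xi)|_g\leq K|\xi|_u^2 .
\end{gather*}
Here $\nabla d\varphi$ is taken with the flat connection of $\R^m$ and the Levi-Civita connection of $g$. The map $\varphi$ need not be injective.
\end{defi}

The whole construction rests on the next lemma. The point is that $K$ is the same in the hypothesis and in the conclusion.

\begin{lema}\label{key}
Let $b$ be large enough in terms of $m$. Put $\Lambda=\log(1+b^2)$ and $K=\Lambda^{m+1}$, and let $\Lambda^{6m+6}\leq a\leq b$. There are $\omega>0$, $\lambda\in(0,\frac12)$ and $C_*\geq1$ with the following property.

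Let $(g,g')$ be an $\omega$-flat pair with $a^2g\leq g'\leq b^2g$, and let $(u,\varphi)$ be a $K$-model of $(N,g)$ on $U$. Let $U'$ be a closed ball such that the ellipsoid $x+\{|\xi|_u\leq1\}$ lies in $U$ for every $x\in U'$. Then there are a $K$-model $(u',\varphi')$ of $(N,g')$ on $U'$ and a smooth homotopy $(\varphi_s)_{0\leq s\leq1}$ from $\varphi|_{U'}$ to $\varphi'$, stationary near $s=0$ and $s=1$, such that on $U'$
\begin{gather}
|\lambda u'-u|\leq1,\qquad|\xi|_{u'}\geq2|\xi|_u,\label{close}\\
C_*^{-1}|\xi|_u\leq|d\varphi_s(\xi)|_g\leq C_*|\xi|_u,\qquad|\partial_s\varphi_s|_g\leq C_*.\label{homotopy}
\end{gather}
\end{lema}

\subsection{Proof of Lemma \ref{key}}

In this subsection the constants implied by $O(\cdot)$, $\lesssim$ and $\approx$ depend only on $m$. We write $o(1)$ for a quantity which tends to $0$ with $\omega$ when $b$ is fixed, uniformly in all the other data. The number $\omega$ is chosen last. Put
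$$
\eta=\Lambda^{-m-1},\qquad r=\eta/K^2,\qquad\delta=b^{-2},\qquad w=u/r^2,\qquad G=D^2w .
$$
Distances in $U$ are measured with the Riemannian metric $G$.

\subsubsection*{Step 0: Charts}
Let $z$ be a point at distance at most $100$ from $U'$. Take affine coordinates centred at $z$ and orthonormal for $G(z)$. On $N$ take a chart given by $\omega$-flatness at $\varphi(z)$, followed by a linear map making $g'$ Euclidean at the origin. By the singular value decomposition we can arrange that
$$
d\varphi(z)=B=\operatorname{diag}(b_1,\dots,b_m),\qquad b_i>0 .
$$
We call this the \emph{chart of $z$}, and write $|\cdot|$ for its Euclidean norms.

With respect to $G$ we have $|D^3w|\lesssim Kr$ and $|\nabla d\varphi|_g\lesssim Kr^2$, while $|d\varphi(\xi)|_g$ lies between $(r/K)|\xi|_G$ and $Kr|\xi|_G$. Since $K^2r=\eta$ and $ar/K\geq\eta^{-2}$, Gronwall's lemma gives, on the ball of radius $1000$ of the chart,
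\begin{equation}\label{chart}
D^2w=I+O(\eta),\quad D^3w=O(\eta),\quad d\varphi=B\bigl(I+O(\eta)\bigr),\quad\eta^{-2}\leq b_i\leq b .
\end{equation}
This ball lies in $U$ because $r$ is small. Note that in the third formula the error stands on the right of $B$.

\subsubsection*{Step 1: Cell decomposition}
Let $Z$ be a maximal $1$-separated set among the points at distance at most $100$ from $U'$, and fix the chart of each $z\in Z$. We move each point of $Z$ by less than $1/10$, to get a set $V$ with the following two properties. They are required in the chart of every $z\in Z$, for distinct points $v_i\in V$ in the ball of radius $50$.
\begin{enumerate}
\item[(a)] For $1\leq k\leq m$, the projection of the simplex $[v_0,\dots,v_k]$ on any coordinate $k$-plane has volume $\gtrsim1$.
\item[(b)] The simplex of $\R^{m+1}$ with vertices $(v_i,w(v_i))$, $0\leq i\leq m+1$, has volume $\gtrsim1$.
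\end{enumerate}

To achieve this, choose the points one at a time. In each relevant chart we impose two kinds of conditions on the new point. Its projection on each coordinate $k$-plane must be at distance at least $\gamma$ from the affine span of the projections of any $k$ earlier points of the ball. It must also satisfy $|w-\ell|\geq\gamma$ whenever $\ell$ is the affine function interpolating $w$ at $m+1$ earlier points of the ball. There are $O(1)$ conditions. Each excludes a set of volume $O(\sqrt\gamma)$, by the uniform convexity of $w$ for the second kind. So they can all be met for some $\gamma=\gamma(m)>0$. Then (a) follows by induction on $k$, and (b) follows from (a).

Let $w_0\geq w$ be the lower convex envelope of $w|_V$. Let $x$ be at distance at most $50$ from $U'$, and let $\ell$ be an affine function supporting $w_0$ at $x$. Then $w-\ell\geq0$ on $V$ and $(w-\ell)(x)\leq0$. By \eqref{chart}, for $|y-x|\leq20$,
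$$
(w-\ell)(y)=\tfrac12|y-c|^2-\tfrac12\varrho^2+O(\eta),\qquad\text{with }|x-c|\leq\varrho .
$$
If $\varrho>4$, some $v\in V$ with $|v-x|\leq6$ has $|v-c|\leq\varrho-2$, and then $(w-\ell)(v)<0$. Hence $\varrho\leq4$. So $w-\ell>0$ on the sphere of radius $10$ about $x$, and by convexity also outside it. By (b), $\ell$ agrees with $w$ at no more than $m+1$ points of $V$.

Thus, near $U'$, the domains of linearity of $w_0$ form a triangulation. We call its $m$-simplices \emph{cells} and its $(m-1)$-simplices \emph{walls}. The cells have diameter $O(1)$, and volume $\gtrsim1$ by (a). Moreover
\begin{equation}\label{w0}
w_0-w=O(1),\qquad dw_0-dw=O(1),
\end{equation}
and by (b) the normal derivative of $w_0$ has a jump $\gtrsim1$ across every wall.

For a vertex $v$, let $t_v$ be the piecewise affine function equal to $1$ at $v$ and to $0$ at the other vertices. On a cell, any $m$ of the $m+1$ forms $dt_v$ are a basis, with uniform bounds. In a chart, let $Y=\sum_vt_v\,\varphi(v)$, and let $B_\sigma$ be the differential of $Y$ on the cell $\sigma$. Applying \eqref{chart} to $B^{-1}\varphi$ gives
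\begin{equation}\label{Bsigma}
B_\sigma=B\bigl(I+O(\eta)\bigr).
\end{equation}

\subsubsection*{Step 2: Smoothing across the walls}
Fix a smooth even probability density $\rho$ supported in the unit ball, and let $\rho_z=\delta^{-m}\rho(\cdot/\delta)$ in the chart of $z\in Z$. Let $(\chi_z)$ be a partition of unity near $U'$, where $\chi_z$ is supported in the ball of radius $3$ about $z$ and has derivatives $O(1)$ up to order $3$. Define
$$
PX=\sum_{z\in Z}\chi_z\cdot(X*\rho_z).
$$
The operator $P$ preserves affine functions and positivity.

From now on we fix $x\in U'$ and a cell $\sigma$ containing $x$, and we work in the chart of a point of $Z$ nearest to $x$. Define the quadratic forms
$$
Q_i(\xi)=\sum_{v\in\sigma}\frac{dt_v(\xi)^2}{(t_v(x)+\delta)^i}\quad(i=1,2),\qquad|\xi|_*=Q_2(\xi)^{1/2}\gtrsim|\xi| .
$$
Let $\cB$ be the ball of radius $3\delta$ about $x$, and choose $C_0=C_0(m)$ so that each $t_v$ varies by at most $C_0\delta$ on $\cB$. Let $\tau$ be the face of $\sigma$ spanned by the vertices with $t_v(x)>C_0\delta$. These $t_v$ are positive on $\cB$, so every cell and every wall meeting $\cB$ contains $\tau$. The other $t_v$ are $O(\delta)$ on $\cB$.

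Write $\xi=\xi_\parallel+\xi_\perp$, with $\xi_\parallel$ tangent and $\xi_\perp$ orthogonal to $\tau$. The numbers $dt_v(\xi_\parallel)$ are the same in all the cells meeting $\cB$, and the forms $dt_v$, $v\in\sigma\setminus\tau$, are a uniform basis of the annihilator of $\tau$. Therefore
\begin{equation}\label{split}
Q_i(\xi)\approx\frac{|\xi_\perp|^2}{\delta^i}+\sum_{v\in\tau}\frac{dt_v(\xi_\parallel)^2}{(t_v(x)+\delta)^i}.
\end{equation}
The same reasoning shows that $Q_i$ changes by a bounded factor if $(x,\sigma)$ is replaced by $(x',\sigma')$ with $x'\in\sigma'\cap\cB$.

Let $X$ be a function on $\cB$ which is smooth on each cell, but possibly discontinuous. We say that $X$ has \emph{size $A$ up to order $j$} if $|\partial_\zeta^iX|\lesssim A|\zeta|_*^i$ on $\cB$ for $0\leq i\leq j$ and all $\zeta$ tangent to $\tau$.

\begin{claim}
If $X$ has size $A$ up to order $j\leq3$, then at $x$ the $j$-th derivatives of $X*\rho_z$ and of $PX$ in the direction $\xi$ are $O(A|\xi|_*^j)$.
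\end{claim}

\begin{proof}
Expand $(\partial_{\xi_\parallel}+\partial_{\xi_\perp})^j$. The walls in $\cB$ are parallel to $\xi_\parallel$, so we may put the derivatives $\partial_{\xi_\parallel}$ on $X$. We put the others on $\rho_z$, where each costs a factor $O(|\xi_\perp|/\delta)$. By \eqref{split}, both $|\xi_\parallel|_*$ and $|\xi_\perp|/\delta$ are $O(|\xi|_*)$. For $PX$, each derivative of $\chi_z$ costs a factor $O(|\xi|)$.
\end{proof}

\subsubsection*{Step 3: The new convex function}
Let
$$
q=-\frac12\sum_{\text{edges }[v,v']}d_{g'}\bigl(\varphi(v),\varphi(v')\bigr)^2\,t_vt_{v'} .
$$
This function is continuous, and on each cell it is a quadratic polynomial with coefficients $O(b^2)$. Since $\sum_vdt_v=0$, on $\sigma$ we have $D^2q(\xi,\xi)=|B_\sigma\xi|^2+o(1)|\xi|^2$. Put
$$
F=\frac{w_0}{\varepsilon}+q-\sum_v\log\Bigl(1+\frac{t_v}\delta\Bigr),\qquad\varepsilon=c_1\delta,\qquad u'=PF .
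$$
Across a wall, the normal derivatives of the last two terms of $F$ jump by $O(1/\delta)$. We fix $c_1=c_1(m)\leq 1$ so small that the jump of $w_0/\varepsilon$ is larger. The singular part of the distribution $D^2F$ is then non-negative.

If $\sigma'$ meets $\cB$, then $B_{\sigma'}=B_\sigma$ on the directions of $\tau$, so $|(B_{\sigma'}-B_\sigma)\xi|\lesssim b|\xi_\perp|\lesssim|\xi|_*$. Averaging the absolutely continuous part of $D^2F$ thus gives, at $x$,
\begin{equation}\label{lower}
D^2(F*\rho_z)(\xi,\xi)\gtrsim|B_\sigma\xi|^2+|\xi|_*^2 .
\end{equation}

Next, let $F_\sigma$ be the quadratic polynomial which equals $w_0/\varepsilon+q$ on $\sigma$, up to the additive constant making $F_\sigma(x)=F(x)$. Then $F-F_\sigma$ has size $1$ up to order $3$, as we check term by term.
\begin{itemize}
\item The difference between $w_0$ and the affine extension of $w_0|_\sigma$ is $O(\delta)$ on $\cB$, and is constant in the directions of $\tau$.
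\item On each cell meeting $\cB$, the difference between $q$ and the extension of $q|_\sigma$ is a polynomial vanishing on the affine span of $\tau$. On $\cB$ it is therefore $O(b^2\delta)=O(1)$, and so are its derivatives along unit vectors tangent to $\tau$.
\item The functions $\log(1+t_v/\delta)$ vary by $O(1)$ on $\cB$, and their derivatives along $\tau$ are controlled by \eqref{split}.
\end{itemize}
Also $F_\sigma*\rho_z-F_\sigma$ is a constant $O(b^2\delta^2)$. Since $\sum\chi_z=1$, the Claim now gives
$$
D^2u'(\xi,\xi)=\sum_z\chi_z\,D^2(F*\rho_z)(\xi,\xi)+O\bigl(|\xi|\,|\xi|_*\bigr).
$$
By \eqref{chart} and \eqref{Bsigma} we have $|\xi|\lesssim\eta^2|B_\sigma\xi|$, so the error term is absorbed by \eqref{lower}. The Claim also provides the upper bounds, and we obtain
\begin{equation}\label{newhessian}
|\xi|_{u'}^2\approx|B_\sigma\xi|^2+|\xi|_*^2,\qquad|D^3u'(\xi,\xi,\xi)|\lesssim|\xi|_{u'}^3 .
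\end{equation}
In particular $|\xi|_{u'}\gtrsim\eta^{-2}|\xi|_u$. Moreover $\varepsilon u'=w+O(1)$ by \eqref{w0}. With $\lambda=\varepsilon r^2$ this reads $\lambda u'=u+O(r^2)$, and \eqref{close} follows.

\subsubsection*{Step 4: The new map}
The map $PY$ accounts for the term $|B_\sigma\xi|$ in \eqref{newhessian}, but it crushes the layers along the walls, where $|\xi|_*$ dominates. We open these layers by adding a displacement of length $O(\Lambda)$.

Let $f(t)=(t+\delta)\log(1+t/\delta)-t$. On $[0,1]$ we have $0\leq f'\leq\Lambda$ and $f''=1/(t+\delta)$. Put
$$
W=C_1\Lambda w_0+\sum_vf(t_v),\qquad p=P\bigl(dW-C_1\Lambda\,dw\bigr),
$$
where $C_1=C_1(m)$ is so large that the jumps of the normal derivative of $W$ are non-negative. By \eqref{w0} and \eqref{split}, the covector field $dW-C_1\Lambda\,dw$ is $O(\Lambda)$ and has size $\Lambda$ up to order $2$. Thus $p=O(\Lambda)$, and at $x$
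\begin{equation}\label{dp}
dp=H+O(\Lambda),\qquad\text{where } H=\sum_z\chi_z\,D^2(W*\rho_z).
\end{equation}
The symmetric matrix $H$ satisfies
\begin{equation}\label{H}
Q_1\lesssim H\lesssim\Lambda Q_1 .
\end{equation}
The lower bound comes from the absolutely continuous part of $D^2W$. For the upper bound, as $H\geq0$, it suffices to treat $\xi_\parallel$ and $\xi_\perp$ separately. We have $H(\xi_\parallel,\xi_\parallel)\lesssim Q_1(\xi)$ by \eqref{split}. We have $H(\xi_\perp,\xi_\perp)\lesssim\Lambda|\xi_\perp|^2/\delta$ because, up to an affine function, $W$ is $O(\Lambda)$-Lipschitz.

For a vertex $v$, consider the isometric factor in the polar decomposition of
$$
d\varphi(v)\colon(\R^m,G(v))\to(T_{\varphi(v)}N,g').
$$
Identifying covectors with vectors through $G(v)$, we view it as a linear map $R_v$ from covectors to $T_{\varphi(v)}N$. In our chart,
\begin{equation}\label{polar}
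R_v=I+O(\eta).
\end{equation}
To see this, consider a path of invertible matrices $A=OS$ in polar form, with $\dot A=AE$. The skew matrix $J=O^{-1}\dot O$ satisfies $JS+SJ=SE-E^TS$. In an eigenbasis of $S$ this gives
$$
J_{ij}=\frac{s_iE_{ij}-s_jE_{ji}}{s_i+s_j},
$$
so $|\dot O|\lesssim|E|$, whatever the eigenvalues $s_i$. Hence the polar factor of $B(I+O(\eta))$ is $I+O(\eta)$, and \eqref{polar} follows from \eqref{chart}.

For $0\leq s\leq1$, let $\psi_s(x)$ be the Riemannian centre of mass \cite{karcher}, for $g'$, of the points $\exp_{\varphi(v)}\bigl(sR_vp(x)\bigr)$ with the weights $(Pt_v)(x)$. This definition uses no chart, and $\psi_s$ is smooth on $U'$. We set $\varphi'=\psi_1$.

As $\omega\to0$, the exponential map and the centre of mass converge in $C^2$, on bounded sets of the chart, to their Euclidean counterparts. The $C^2$ norms of $Pt_v$ and $p$ are bounded in terms of $b$. Hence, in the $C^2$ norm near $x$,
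\begin{equation}\label{psi}
\psi_s=PY+sRp+o(1),\qquad\text{where } R=\sum_v(Pt_v)R_v=I+O(\eta).
\end{equation}
The difference between $Y$ and the affine extension of $Y|_\sigma$ has size $b\delta\leq1$ up to order $2$, and each $t_v$ has size $1$. So the Claim and \eqref{newhessian} give
\begin{equation}\label{upper}
|d\varphi'(\xi)|_{g'}\lesssim\Lambda|\xi|_{u'},\qquad|\nabla d\varphi'(\xi,\xi)|_{g'}\lesssim\Lambda|\xi|_{u'}^2 .
\end{equation}

\subsubsection*{Step 5: The Jacobian}
It remains to bound $d\varphi'$ from below. This is where the general position (a) is needed.

By \eqref{Bsigma}, $d(PY)=B(I+O(\eta))+O(b\delta)$. Also $dR=O(1)$. Any matrix $O(\Lambda)$ can be written $B\cdot O(\eta)$, because $b_i\geq\eta^{-2}$. So \eqref{dp} and \eqref{psi} give
$$
d\psi_s=B(I+E)+sRH,\qquad E=O(\eta).
$$
Put $\widetilde H=RH(I+E)^{-1}$. As $B$ is diagonal,
\begin{equation}\label{det}
\det d\psi_s=\det(I+E)\sum_{J\subset\{1,\dots,m\}}s^{|J|}\Bigl(\prod_{i\notin J}b_i\Bigr)\det\widetilde H_{JJ},
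\end{equation}
where $\widetilde H_{JJ}$ is the principal submatrix indexed by $J$.

For $0\leq k\leq m$, let $\mu_k$ be the product of the $k$ largest numbers among the $(t_v(x)+\delta)^{-1}$, $v\in\sigma$. Then
$$
\|{\wedge^k}Q_1\|\lesssim\mu_k,\qquad\|{\wedge^k}Q_2\|\lesssim\mu_k^2 .
$$
The exterior product of $k$ of the forms $dt_v$ has norm $\approx1$, and its kernel is tangent to the face spanned by the other vertices of $\sigma$. Up to a bounded factor, its coordinate of index $J$ is the volume of the projection of that face on the complementary coordinate plane. By (a), all these coordinates have absolute value $\gtrsim1$. The Cauchy--Binet formula then gives $\det(Q_1)_{JJ}\gtrsim\mu_k$ for \emph{every} $J$ with $k$ elements.

By \eqref{H} we get $\det H_{JJ}\gtrsim\mu_k$ and $\|{\wedge^k}H\|\lesssim\Lambda^k\mu_k$. Since $\eta\Lambda^k\leq1/\Lambda$,
$$
\det\widetilde H_{JJ}=\det H_{JJ}+O\bigl(\eta\|{\wedge^k}H\|\bigr)\gtrsim\mu_k .
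$$
So there is no cancellation in \eqref{det}, and
\begin{equation}\label{detlower}
\det d\psi_s\gtrsim\sum_{k=0}^ms^k\mu_k\,\|{\wedge^{m-k}}B\| .
\end{equation}
On the other hand, \eqref{newhessian}, \eqref{Bsigma} and the Cauchy--Binet formula give
$$
(\det D^2u')^{1/2}\lesssim\sum_{k=0}^m\|{\wedge^k}Q_2\|^{1/2}\,\|{\wedge^{m-k}}B_\sigma\|\lesssim\sum_{k=0}^m\mu_k\,\|{\wedge^{m-k}}B\| .
$$
Thus the singular values of $d\varphi'$, with respect to $|\cdot|_{u'}$ and $g'$, have product $\gtrsim1$. By \eqref{upper} each is $O(\Lambda)$, so each is $\gtrsim\Lambda^{1-m}$. Together with \eqref{newhessian} and \eqref{upper}, this shows that $(u',\varphi')$ is a $K$-model of $(N,g')$ when $b$ is large.

\subsubsection*{Step 6: The homotopy}
First join $\varphi$ to $\psi_0$ along $g'$-geodesics. In a chart this is the affine interpolation, up to $o(1)$ in $C^1$. So all the intermediate maps have differential $B(I+O(\eta))$. Then follow $\psi_s$, whose Jacobian is $\gtrsim\det B$ by \eqref{detlower}. Along both homotopies the differentials and the speeds are bounded in terms of $b$. A smooth reparametrisation gives \eqref{homotopy}, and the proof of Lemma \ref{key} is complete. \qed

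\subsection{From the models to a convex domain}

Choose $T$ so large that $a=e^T$ and $b=e^{\kappa T}$ satisfy the hypotheses of Lemma \ref{key}. This is possible because $\Lambda$ grows linearly in $T$. Let $K,\omega,\lambda,C_*$ be given by the lemma, and put $r_0=2C_*^2+2$. Decrease $\omega$ so that $1/\omega>r_0+2$ and so that the inverse of any $\omega$-flat chart, together with $|x|^2/2$, is a $K$-model. Finally choose $L$ as in \S\ref{horo}.

Fix a point $o=(y_0,0)$ of $M=N\times\R$ and an integer $j\geq1$. In what follows, $C$ denotes constants which do not depend on $j$. For $k\geq0$ put
$$
g^{(k)}=L^2g_{(k-j)T},\qquad U_k=\{x\in\R^m:|x|\leq r_0+2^{1-k}\}.
$$
Let $u_0=|x|^2/2$, and let $\varphi_0$ be the inverse of an $\omega$-flat chart for $(g^{(0)},g^{(1)})$ centred at $y_0$. By \eqref{expansion} we can apply Lemma \ref{key} repeatedly. We obtain $K$-models $(u_k,\varphi_k)$ of $(N,g^{(k)})$ on $U_k$, joined by homotopies $\varphi_t$, $t\in[k,k+1]$. The condition on the balls holds at each stage because \eqref{close} gives
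\begin{equation}\label{growth}
|\xi|_{u_k}\geq2^k|\xi| .
\end{equation}
By \eqref{close} again, the functions $\lambda^ku_k$ converge on $\{|x|\leq r_0\}$ to a convex function $u$, and $|u-\lambda^ku_k|\leq2\lambda^k$. Let
$$
\cC_j=\{(x,y):|x|<r_0,\ y>u(x)\}.
$$

Fix $k_0$ with $50K\,2^{-k_0}<1$, and let $|x|\leq r_0-1$ and $k\geq k_0$. The bound on $D^3u_k$ says that $s\mapsto1/|\xi|_{u_k}$, evaluated at $x+s\xi$, is $K/2$-Lipschitz. Hence, if $|\xi|_{u_k}=1/K$ at $x$, then
$$
\frac4{9K^2}\leq\Delta_\xi u_k(x)\leq4 .
$$
Now $|\lambda^{-k}\Delta_\xi u-\Delta_\xi u_k|\leq8$, and $\Delta_{s\xi}u_k\geq s\Delta_\xi u_k$ for $s\geq1$. So the set $\{\xi:\Delta_\xi u(x)\leq12\lambda^k\}$ lies between the balls of radii $1/K$ and $45K$ for $|\cdot|_{u_k}$.

Use the coordinates $(x,t)$ given by $y=u(x)+\lambda^t$. By \eqref{depth} and Lemma \ref{epigraph}, on the region
$$
D_j=\{(x,t):|x|<r_0-1,\ t>k_0\}
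$$
the Hilbert metric of $\cC_j$ is comparable to $|dt|+|dx|_{u_{\lfloor t\rfloor}}$, with constants independent of $j$.

Define
$$
\Psi_j(x,t)=\bigl(\varphi_t(x),(t-j)T\bigr)\in N\times\R=M .
$$
Its differential is block triangular. By \eqref{homotopy} and \eqref{expansion}, it pulls the metric of $M$ back to a metric which is also comparable to $|dt|+|dx|_{u_{\lfloor t\rfloor}}$. Therefore $\Psi_j\colon D_j\to M$ is a local homeomorphism which changes the lengths of paths by a factor at most $C$.

\subsection{Conclusion}

We first find a preimage of $o$. Solve $\varphi_t(x(t))=y_0$, starting from $x(0)=0$. By \eqref{homotopy} and \eqref{growth}, $|\dot x(t)|\leq C_*^2\,2^{-\lfloor t\rfloor}$. So the solution exists for all $t\geq0$, and $|x(t)|\leq r_0-2$. For $j>k_0$ the point $p_j=(x(j),j)$ lies in $D_j$, and $\Psi_j(p_j)=o$.

Fix $\varrho>0$. Along a path of Hilbert length at most $\varrho$ issued from $p_j$, and as long as it stays in $D_j$, the coordinate $t$ varies by at most $C\varrho$ and the coordinate $x$ by at most $C\varrho\,2^{C\varrho+1-j}$. So for $j$ large the closed Hilbert ball $\cB_j$ of radius $\varrho$ about $p_j$ lies in $D_j$.

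Since $\cB_j$ is compact, the geodesics of length less than $\varrho/C$ issued from $o$ lift through $\Psi_j$ to paths issued from $p_j$. Their endpoints define a continuous map
$$
\Theta_j\colon B_M(o,\varrho/C)\to\cB_j,\qquad\Psi_j\circ\Theta_j=\mathrm{id}.
$$
The balls of $M$ are convex, so $\Theta_j$ is $C$-Lipschitz. The ball $\cB_j$ is convex, so $\Psi_j$ is $C$-Lipschitz on it. Hence $\Theta_j$ is a $C$-bi-Lipschitz embedding.

Let $\varrho$ tend to infinity with $j$. By Benz\'ecri's theorem, after applying projective maps and passing to a subsequence, $(\cC_j,p_j)$ converges to a pointed bounded convex domain $(\cC,p)$. By Ascoli's theorem, a subsequence of the $\Theta_j$ converges to a $C$-bi-Lipschitz embedding $\Theta\colon M\to\cC$. Its image is closed because $M$ is complete, and open by invariance of domain. So $\Theta$ is onto, which proves Theorem \ref{main}(1). \qed

\section{Gromov hyperbolic Hilbert geometries are bi-Lipschitz to pinched Hadamard manifolds}

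We now prove Theorem \ref{main}(2). We use one result of Benoist \cite{be1}: a convex domain with Gromov hyperbolic Hilbert metric is, in a bounded chart, strictly convex with $C^1$ boundary.

Let $\cC$ be such a domain. Sending a tangent hyperplane to infinity, we write $\cC$ as the epigraph of a $C^1$ convex function $u$ defined on all of $\R^m$.

\begin{lema}\label{doubling}
There is $D\geq2$ such that $\Delta_{2\xi}u(x)\leq D\,\Delta_\xi u(x)$ for all $x$ and $\xi$.
\end{lema}

\begin{proof}
Otherwise, restricting $u$ to lines and normalising, we find convex functions $f_i\geq0$ on $\R$ with
$$
f_i(0)=0,\qquad f_i(2)+f_i(-2)=1,\qquad f_i(1)+f_i(-1)\to0,
$$
whose epigraphs are affinely equivalent to plane sections of $\cC$. A subsequence of these epigraphs converges to a convex subset of the upper half-plane, with non-empty interior, whose boundary contains $[-1,1]\times\{0\}$. The limit contains no line, for otherwise it would be the whole half-plane, contrary to $\max f_i(\pm2)\geq1/2$. Gromov's four-point condition passes to plane sections and to limits with the same constant. So the limit is Gromov hyperbolic and is not strictly convex, a contradiction.
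\end{proof}

For $k\in\Z$, write $\|\cdot\|_{x}^{(k)}=\|\cdot\|_{x,D^{-k}}$. By Lemma \ref{doubling} and \eqref{depth},
\begin{equation}\label{levels}
2\|\cdot\|_x^{(k)}\leq\|\cdot\|_x^{(k+1)}\leq D\|\cdot\|_x^{(k)} .
\end{equation}

These norms vary slowly with $x$. Indeed, let $\|\xi\|_{x,d}\leq1/10$, $p=(x,u(x)+d)$ and $p'=p+(\xi,du(\xi))$. By the proof of Lemma \ref{epigraph}, $p'-p\in\frac13\cM_p$. By convexity, $\cM_p$ and $\cM_{p'}$ are then comparable. Their projections on $\R^m$ are comparable to the unit balls of $\|\cdot\|_{x,d}$ and $\|\cdot\|_{x+\xi,d}$ respectively, because the height of $p'$ above the graph lies in $[9d/10,d]$.

Take John ellipsoids and a partition of unity adapted to a slowly varying norm \cite[\S1.4]{hor}. We get smooth Riemannian metrics $G_k$ on $\R^m$ whose norms are uniformly comparable to $\|\cdot\|_x^{(k)}$, and whose first two derivatives, measured with $G_k$, are uniformly bounded. Put
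$$
h(s)=\log\bigl(1+(2D^2)^s\bigr),\qquad g_t=\sum_{k\in\Z}h(t-k)^2\,G_k .
$$
The function $h$ is positive, with $h'>0$ and $h''>0$. It grows linearly at $+\infty$ and decays like $(2D^2)^s$ at $-\infty$. By \eqref{levels} the series converges, $g_t$ is comparable to $G_{\lfloor t\rfloor}$, and its derivatives of order at most $2$ in $(x,t)$, measured with $dt^2+g_t$, are bounded. By Lemma \ref{epigraph}, for every $L>0$ the metric $dt^2+L^2g_t$ on $\R^m\times\R$ is bi-Lipschitz to $(\cC,d_\cC)$. In particular it is complete.

To compute its curvature, first freeze $x$ in the coefficients of $g_t$. The hypersurfaces $\{t=\mathrm{const}\}$ are then flat, with second fundamental form
$$
\tfrac12\dot g=\sum_khh'\,G_k\geq c\,g ,
$$
where $c>0$ is uniform. By the Cauchy--Schwarz inequality, $\frac14\dot g\,g^{-1}\dot g\leq\sum_kh'^2G_k$, so
$$
\tfrac12\ddot g-\tfrac14\dot g\,g^{-1}\dot g\geq\sum_khh''\,G_k\geq c\,g .
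$$
By the Gauss equation, the first inequality bounds the curvature of the horizontal planes by $-c^2$. The second bounds the curvature of the planes containing $\partial_t$ by $-c$. The mixed components of the curvature tensor vanish by the Codazzi equation. So the frozen metric has pinched negative curvature, with uniform bounds.

Finally, in affine coordinates orthonormal for $L^2g_t$ at a given point, the first and second derivatives of the metric which involve $x$ are $O(1/L)$. The curvature of $dt^2+L^2g_t$ therefore differs from that of the frozen metric by $O(1/L)$. For $L$ large it lies between two negative constants, which completes the proof of Theorem \ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{be1} Y.~Benoist, \emph{Convexes hyperboliques et fonctions quasisym\'etriques}, Publ. Math. IH\'ES \textbf{97} (2003), 181--237.

\bibitem{be2} Y.~Benoist, \emph{Convexes hyperboliques et quasiisom\'etries}, Geom. Dedicata \textbf{122} (2006), 109--134.

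\bibitem{benz} J.-P.~Benz\'ecri, \emph{Sur les vari\'et\'es localement affines et localement projectives}, Bull. Soc. Math. France \textbf{88} (1960), 229--332.

\bibitem{bernig} A.~Bernig, \emph{Hilbert geometry of polytopes}, Arch. Math. \textbf{92} (2009), 314--324.

\bibitem{bdg} J.-D.~Boissonnat, R.~Dyer and A.~Ghosh, \emph{Delaunay triangulation of manifolds}, Found. Comput. Math. \textbf{18} (2018), 399--431.

\bibitem{cv1} B.~Colbois and P.~Verovic, \emph{Hilbert geometry for strictly convex domains}, Geom. Dedicata \textbf{105} (2004), 29--42.

\bibitem{cv2} B.~Colbois and P.~Verovic, \emph{Hilbert domains that admit a quasi-isometric embedding into Euclidean space}, Adv. Geom. \textbf{11} (2011), 465--470.

\bibitem{hor} L.~H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem{ir} M.~Islam and G.~Rago, \emph{Coarse higher medians, symmetric spaces, and convex projective geometry}, arXiv:2607.05036.

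\bibitem{kap} M.~Kapovich, \emph{Convex projective structures on Gromov--Thurston manifolds}, Geom. Topol. \textbf{11} (2007), 1777--1830.

\bibitem{kv} V.~Kapovitch, \emph{Curvature bounds via Ricci smoothing}, Illinois J. Math. \textbf{49} (2005), 259--263.

\bibitem{karcher} H.~Karcher, \emph{Riemannian center of mass and mollifier smoothing}, Comm. Pure Appl. Math. \textbf{30} (1977), 509--541.

\bibitem{kn} A.~Karlsson and G.~Noskov, \emph{The Hilbert metric and Gromov hyperbolicity}, Enseign. Math. \textbf{48} (2002), 73--89.

\bibitem{shi} W.-X.~Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. \textbf{30} (1989), 223--301.

\bibitem{thu} W.~Thurston, \emph{The theory of foliations of codimension greater than one}, Comment. Math. Helv. \textbf{49} (1974), 214--231.

\bibitem{ver} C.~Vernicos, \emph{Lipschitz characterisation of polytopal Hilbert geometries}, arXiv preprint, December 2008.

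\end{thebibliography}

\end{document}
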